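\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{otherthm}[lemma]{Theorem}
\newtheorem*{corol}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\PH}{\mathrm{PH}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\title[Compact center foliations under large deformations]{Partially hyperbolic diffeomorphisms with a uniformly compact center foliation: large deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the partially hyperbolic $C^1$-diffeomorphisms with an invariant uniformly compact center foliation fill whole connected components of the space of partially hyperbolic diffeomorphisms, and that the leaf conjugacy class is constant on each of these components. Nothing is assumed on the center dimension, on the finite holonomy groups or on the quotient dynamics. In the component of a skew product, the center stable and center unstable foliations are moreover unique, and they have no compact leaf. Dynamical coherence alone does not exclude such leaves: we construct, on a closed $4$-manifold, an open set of dynamically coherent diffeomorphisms for which both foliations have a compact leaf.
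\end{abstract}
\maketitle

\section{Introduction}

For Anosov diffeomorphisms, structural stability is automatically a global statement. Every member of a path of Anosov diffeomorphisms is stable, so the two ends of the path are conjugate. This paper is about the corresponding statement for partially hyperbolic systems, where the same reasoning is not available.

Let $M$ be a closed connected manifold. A $C^1$-diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there is a continuous $Df$-invariant splitting into non-trivial bundles
$$TM=E^s\oplus E^c\oplus E^u$$
such that some iterate of $Df$ contracts $E^s$, expands $E^u$ and, at every point, stretches the vectors of $E^c$ more than those of $E^s$ and less than those of $E^u$. We fix the three dimensions and write $\PH(M)$ for the resulting $C^1$-open set. The diffeomorphism is \emph{dynamically coherent} if $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$ are tangent to invariant foliations.

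By \cite{HPS}, a plaque expansive center foliation persists under small perturbations, up to \emph{leaf conjugacy}. However, a partially hyperbolic diffeomorphism need not have a center foliation \cite{RRU1}. Along a path in $\PH(M)$, the neighborhoods given by \cite{HPS} might therefore shrink to nothing at some parameter, where center leaves merge or become unbounded. Martinchich \cite[Question 1]{M} asks whether a plaque expansive center foliation persists on the whole connected component.

The answer is known to be positive for linear Anosov maps of tori \cite{FPS} and of nilmanifolds \cite{P}, and for discretized Anosov flows \cite{M} (see also \cite{BFP} in dimension $3$).

\vskip 2mm
We consider center foliations which are \emph{uniformly compact}: all leaves are compact and have finite holonomy. Two partial results are available for them. Martinchich \cite[Theorem A']{M} treats the case $\dim E^c=1$. Pi\~neyr\'ua and Sambarino \cite{PS} allow any center dimension for \emph{fibered lifted} systems, whose definition involves a global product structure in the universal cover. That structure is present over the known Anosov diffeomorphisms, but its existence over an arbitrary one is an open problem. It is also unknown whether the holonomy can always be removed by a finite cover of $M$; this is part of a question of Pugh, see \cite{Go}. Our first result needs none of these hypotheses.

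\begin{thm}[Global stability]\label{t.global}
Let $f\in\PH(M)$ have an invariant uniformly compact center foliation $\cF^c_f$, and let $g$ be in the connected component of $f$ in $\PH(M)$. Then $g$ has an invariant uniformly compact center foliation $\cF^c_g$. Furthermore, there is a homeomorphism $H$, homotopic to the identity, which maps $\cF^c_f$ onto $\cF^c_g$ and satisfies $H(f(L))=g(H(L))$ for every leaf $L$ of $\cF^c_f$.
\end{thm}

\begin{corol}
Having an invariant uniformly compact center foliation is an open and closed property in $\PH(M)$. The homeomorphism induced by $f$ on $M/\cF^c_f$ is a topological factor of every diffeomorphism in the component of $f$.
\end{corol}

The main tool is the \emph{unstable projection} of Bohnet and Bonatti \cite{BB}. They compare two nearby center leaves along unstable leaves, after lifting them to a holonomy cover on which the projection is single valued. The size of the projection is then controlled along the whole leaf, and it is expanded by the dynamics.

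The scale at which this control holds depends on the foliation and could degenerate along a path. We use it only after many backward iterations, and so obtain an expansivity constant which does not depend on that scale. It remains to prove a stability theorem on neighborhoods of uniform size. This two-step plan is the one followed in \cite{M} for one-dimensional center. We give a short proof of the second step in any dimension, by continuing the center stable and the center unstable foliation separately.

The same continuation applies to a single submanifold, and this leads to a uniqueness statement. We call $f\in\PH(M)$ a \emph{skew product} if there is a $C^1$-fibration $\pi\colon M\to B$, with connected fibers tangent to $E^c$, which semiconjugates $f$ to an Anosov diffeomorphism.

\begin{thm}[Uniqueness]\label{t.unique}
Let $g$ be in the connected component of a skew product. Then exactly one foliation is tangent to $E^{cs}_g$, and every complete immersed manifold tangent to $E^{cs}_g$ is contained in one of its leaves. The same holds for $E^{cu}_g$. In particular, $g$ has only one invariant uniformly compact center foliation, and no closed manifold is tangent to $E^{cs}_g$ or to $E^{cu}_g$.
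\end{thm}

Uniqueness of the uniformly compact center foliation is asked for in \cite[Section 8]{BB} and proved in \cite{M} when $\dim E^c=1$. Theorem~\ref{t.unique} gives it on these components in every dimension.

One may wonder whether the absence of compact leaves has anything to do with compactness of the center. In dimension $3$, an invariant foliation tangent to $E^{cu}$ never has a compact leaf \cite{RRU2}. Ures and Yu \cite{UY} have recently obtained results in the same direction on $\mathbb T^4$, when $\dim E^s=\dim E^c=1$. We show that the theorem of \cite{RRU2} fails as soon as the dimension is $4$.

\begin{thm}[Compact leaves]\label{t.example}
There is a closed $4$-manifold with a $C^\infty$ partially hyperbolic diffeomorphism $f$ such that $\dim E^c=2$, the bundles $E^{cs}$ and $E^{cu}$ are tangent to invariant $C^1$-foliations, and each of these foliations has a compact leaf. Every diffeomorphism $C^1$-close to $f$ is dynamically coherent, with a compact center stable leaf and a compact center unstable leaf.
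\end{thm}

\textbf{Plan of the paper.} Section~\ref{s.prelim} collects what we need about foliations, with constants that are uniform in the diffeomorphism. Section~\ref{s.projection} deals with the unstable projection and with expansivity. Theorem~\ref{t.global} is proved in Section~\ref{s.global} and Theorem~\ref{t.unique} in Section~\ref{s.unique}. The last section contains the example of Theorem~\ref{t.example} and some comments.

\section{Preliminaries on foliations}\label{s.prelim}

Foliations have continuous charts and $C^1$-leaves tangent to a continuous distribution. A leaf meets a chart in countably many plaques, so a path contained in a leaf is continuous for the leaf topology. A \emph{complete $cs$-manifold} of $f$ is a connected $C^1$-immersed manifold, tangent to $E^{cs}_f$ and complete for the induced metric. The same terminology applies to the other bundles.

\subsection{Coherent structures}
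A \emph{coherent structure} for $f$ is a pair of invariant foliations $\cF^{cs}$, $\cF^{cu}$ tangent to $E^{cs}$, $E^{cu}$. They are subfoliated by the stable and the unstable foliation respectively (see \cite{BW}), and they intersect in an invariant center foliation $\cF^c$. We use the following result.

\begin{otherthm}[{\cite[Theorem 1 and Section 7]{BB}}]\label{t.BB}
Every invariant uniformly compact center foliation is the center foliation of a coherent structure. The foliations $\cF^{cs}$ and $\cF^{cu}$ of that structure have no compact leaf.
\end{otherthm}

\subsection{Holonomy covers and equicontinuity}
We isolate the property which holonomy covers provide in \cite[Section 3]{BB}.

\begin{defn}
A foliation is \emph{equicontinuous} if for every $\eta>0$ there is $\nu>0$ with the following property. If $\gamma\colon[0,1]\to M$ is a path in a leaf and $d(y,\gamma(0))<\nu$, then there is a path $\sigma$ in the leaf of $y$ such that $\sigma(0)=y$ and $d(\sigma(t),\gamma(t))<\eta$ for all $t$.
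\end{defn}

The length of $\gamma$ is not restricted. Equicontinuity and uniform compactness are both preserved by homeomorphisms of $M$.

\begin{lemma}\label{l.equi}
A uniformly compact foliation of $M$ is equicontinuous.
\end{lemma}

\begin{proof}
Let $L$ be a leaf and $\widetilde L$ its holonomy cover, which is compact. By Reeb stability (see \cite[Section 2.4]{CC}), there are a compact saturated neighborhood $V$ of $L$, a compact metric space $D$ and a finite covering $P\colon\widetilde L\times D\to V$ which maps each $\widetilde L\times\{a\}$ onto a leaf.

Let $V'\subset\operatorname{int}V$ be a compact neighborhood of $L$. A leafwise path $\gamma$ starting in $V'$ lifts to a path $(\tilde\gamma,a)$. If $y$ is close to $\gamma(0)$, it has a lift $(z,b)$ close to $(\tilde\gamma(0),a)$, uniformly in $\gamma$. Modify $\tilde\gamma$ near $t=0$ to get a uniformly close path $\tilde\sigma$ starting at $z$. As $P$ is uniformly continuous, $\sigma=P(\tilde\sigma,b)$ is uniformly close to $\gamma$. Finitely many sets $V'$ cover $M$, and the lemma follows.
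\end{proof}

\subsection{Plaques of uniform size}
The transverse modulus of continuity of a foliation is not controlled by its tangent bundle. The shape of each individual plaque is.

\begin{lemma}\label{l.plaques}
Given $g_0\in\PH(M)$, there are a Riemannian metric, a neighborhood $\cU_0$ of $g_0$ and constants $r>0$, $\Lambda>1$ and $0<\lambda<1<C<2$, with $C\lambda<1$, such that every $f\in\cU_0$ satisfies
$$\|Df|_{E^s}\|\le\lambda,\qquad \|Df^{-1}|_{E^u}\|\le\lambda,\qquad \|Df^{\pm1}\|\le\Lambda,$$
and such that the following holds. Call \emph{plaque at $x$} the ball of radius $10r$ about $x$ in a complete manifold tangent to one of the bundles $E^s,E^c,E^u,E^{cs},E^{cu}$ of some element of $\cU_0$.
\begin{enumerate}
\item[(a)] A plaque is an embedded disc, whose intrinsic distance is at most $C$ times the distance in $M$. A path of the complete manifold which starts at $x$, and has diameter at most $2r$ in $M$, stays in the plaque at $x$.
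\item[(b)] If $d(x,y)\le r$, a $cs$-plaque at $x$ and a $u$-plaque at $y$ meet in exactly one point. This point depends continuously on the plaques, and its intrinsic distances to $x$ and to $y$ are at most $Cd(x,y)$. The two plaques may come from different elements of $\cU_0$. The same holds for $cu$-plaques and $s$-plaques.
\item[(c)] For a coherent structure, a point $r$-close to $x$ which lies in the $cs$-plaque and in the $cu$-plaque at $x$ lies in the center plaque at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an adapted metric for $g_0$ \cite{Gou}, and choose $\lambda$ and $C$ so that the inequalities are strict. Make the three bundles orthogonal without changing the metric on each of them, and approximate the result by a smooth metric.

The splitting depends continuously on the point and on the diffeomorphism. So, if $r$ and $\cU_0$ are small, every ball of radius $100r$ has coordinates in which the metric is almost Euclidean and the bundles of all $f\in\cU_0$ are almost the coordinate planes. Plaques are then graphs with Lipschitz constant as small as we like. This gives (a), and (b) and (c) follow from the contraction principle.
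\end{proof}

\textbf{Notation.} For a foliation $\cF^*_f$, we denote by $W^*_{f,\loc}(x)$ its plaque at $x$. We write $x\sim^*_f y$ if $d(x,y)\le r$ and $y\in W^*_{f,\loc}(x)$. The index $f$ is dropped when there is only one diffeomorphism.

\begin{rem}\label{r.sim}
By (a), $\sim^*$ is an equivalence relation on every set of diameter at most $r$. For an invariant foliation, it is preserved by $f^{\pm1}$ on pairs at distance less than $r/(2\Lambda)$. If a homeomorphism $h$ is $r/10$-close to the identity and maps $\cF^*_f$ onto $\cF^*_g$, then $x\sim^*_fy\Leftrightarrow h(x)\sim^*_gh(y)$ whenever $d(x,y)\le r/10$. We use these facts without further mention.
\end{rem}

Until the end of Section~\ref{s.unique}, the data of Lemma~\ref{l.plaques} are fixed. The symbol $O(\eps)$ stands for a quantity bounded by $\eps$ times a constant depending only on $\lambda$, $C$ and $\Lambda$.

\section{The unstable projection}\label{s.projection}

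Here $f\in\cU_0$ has a coherent structure with equicontinuous center foliation. Our goal is an expansivity constant which does not depend on $f$.

The idea is as follows. Two nearby pseudo orbits give a chain of short unstable segments, each obtained from the image of the previous one by sliding along center leaves. Pulling the chain back to time $0$, we see that the first segment can be slid to an arbitrarily short one. Equicontinuity forbids this unless the segment is a point.

\subsection{Sliding along center leaves}
A \emph{center pair} consists of two paths $\gamma,\gamma'\colon[0,1]\to M$, each contained in a center leaf, such that $\gamma'(t)\in W^u(\gamma(t))$ and $d^u(\gamma(t),\gamma'(t))\le r/4$ for all $t$. Center pairs can be reversed and concatenated, and $f^{-1}$ maps center pairs to center pairs. The next lemma is the form in which we use the projection distance of \cite[Section 4.2]{BB}.

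\begin{lemma}\label{l.pair}
For every $\eta\in(0,r/4)$ there is $\nu>0$ such that every center pair with $d^u(\gamma(0),\gamma'(0))<\nu$ satisfies $d^u(\gamma(t),\gamma'(t))\le C\eta$ for all $t$.
\end{lemma}

\begin{proof}
Take $\nu$ from the definition of equicontinuity, and let $\sigma$ be a center path which starts at $\gamma'(0)$ and stays $\eta$-close to $\gamma$. The paths $\sigma$ and $\gamma'$ lie in center stable leaves and remain at distance at most $r/2$. Hence the truth of the relation $\gamma'(t)\sim^{cs}\sigma(t)$ is locally constant in $t$. It holds at $t=0$, so it holds for all $t$. Thus $\gamma'(t)$ is the intersection point of $W^{cs}_\loc(\sigma(t))$ and $W^u_\loc(\gamma(t))$, and Lemma~\ref{l.plaques}(b) gives the bound.
\end{proof}

\subsection{Expansivity at a uniform scale}
A sequence $(x_k)_{k\ge0}$ is a \emph{$cs$-pseudo orbit with jumps at most $\delta$} if $x_{k+1}\sim^{cs}f(x_k)$ and $d(x_{k+1},f(x_k))\le\delta$ for all $k$.

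\begin{prop}\label{p.expansive}
There is $\delta>0$, depending only on $r,\lambda,C,\Lambda$, with the following property. Let $f\in\cU_0$ have a coherent structure with equicontinuous center foliation. If $(x_k)$ and $(y_k)$ are $cs$-pseudo orbits with jumps at most $\delta$, and $d(x_k,y_k)\le\delta$ for all $k\ge0$, then $x_0\sim^{cs}y_0$.
\end{prop}

\begin{proof}
We take $\delta$ so small that the finitely many quantities $O(\delta)$ below are less than $r/(10\Lambda)$.

We first remove the stable component of the jumps. Put $p_0=x_0$ and
$$p_{k+1}=W^{cu}_\loc(f(p_k))\cap W^s_\loc(x_{k+1}).$$
By Lemma~\ref{l.plaques}(b), the numbers $s_k=d^s(p_k,x_k)$ satisfy $s_{k+1}\le C(\lambda s_k+\delta)$. By induction, $p_k$ is well defined and $s_k\le C\delta/(1-C\lambda)$. Now put
$$q_k=W^{cs}_\loc(y_k)\cap W^u_\loc(p_k).$$
The points $x_{k+1},y_{k+1},p_{k+1},q_{k+1}$ and the images of $x_k,y_k,p_k,q_k$ are all $O(\delta)$-close to each other. We have
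$$p_{k+1}\sim^{cs}x_{k+1}\sim^{cs}f(x_k)\sim^{cs}f(p_k),\qquad q_{k+1}\sim^{cs}y_{k+1}\sim^{cs}f(y_k)\sim^{cs}f(q_k).$$
Since also $p_{k+1}\sim^{cu}f(p_k)$, Lemma~\ref{l.plaques}(c) provides a center path $\gamma_k$ of length $O(\delta)$ from $f(p_k)$ to $p_{k+1}$. Let
$$\gamma'_k(t)=W^{cs}_\loc(f(q_k))\cap W^u_\loc(\gamma_k(t)).$$
This path goes from $f(q_k)$ to $q_{k+1}$. It lies in the center plaque of $f(q_k)$, because $\gamma_k'(t)\sim^{cu}\gamma_k(t)\sim^{cu}f(p_k)\sim^{cu}f(q_k)$. So $(\gamma_k,\gamma'_k)$ is a center pair.

The center pairs $f^{-(j+1)}(\gamma_j,\gamma_j')$, $0\le j<k$, concatenate to a center pair joining $(p_0,q_0)$ to $(f^{-k}(p_k),f^{-k}(q_k))$. The last two points are at unstable distance at most $\lambda^kr$. Given $\eta\in(0,r/4)$, choose $k$ with $\lambda^kr<\nu$ and apply Lemma~\ref{l.pair} to the reversed pair. We get $d^u(p_0,q_0)\le C\eta$. As $\eta$ is arbitrary, $x_0=p_0=q_0\sim^{cs}y_0$.
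\end{proof}

\begin{rem}
Applied to $f$ and to $f^{-1}$, the proposition shows that $\cF^c$ is plaque expansive. For uniformly compact foliations this is known, see \cite{BB,PSW}. What we need is that $\delta$ is independent of $f$: the modulus of equicontinuity only affects the choice of $k$.
\end{rem}

\section{Global stability}\label{s.global}

Choose $\eps>0$, and a neighborhood $\cU\subset\cU_0$ of $g_0$ in which any two diffeomorphisms, as well as their inverses, are $\eps$-close in the $C^0$-distance. We take $\eps$ so small that the finitely many quantities $O(\eps)$ in this section and the next one are less than $\min\{\delta,r/(10\Lambda)\}$. Thus $\cU$ depends only on $g_0$.

\subsection{Continuation of a center stable manifold}
We use the classical shadowing construction, with the unstable leaves of the new diffeomorphism as transversals.

Let $f,g\in\cU$, let $S$ be a complete $cs$-manifold of $f$, and let $S_n=f^n(S)$. We denote a point of an immersed manifold and its image in $M$ by the same letter. For $x\in S_n$, let $\hat f(x)\in S_{n+1}$ be the point where the plaque of $S_{n+1}$ at $f(x)$ meets $W^u_{g,\loc}(g(x))$. The map $\hat f\colon S_n\to S_{n+1}$ is continuous. The point $\hat f(x)$ is $C\eps$-close to $f(x)$ inside $S_{n+1}$, and $C\eps$-close to $g(x)$ inside $W^u_g(g(x))$.

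\begin{lemma}\label{l.continuation}
The maps $g^{-m}\circ\hat f^{\,m}\colon S_n\to M$ converge uniformly, as $m\to\infty$, to a continuous map $h_n$. It has the following properties.
\begin{enumerate}
\item $h_n(x)\in W^u_g(x)$, at distance $O(\eps)$ from $x$, and $g\circ h_n=h_{n+1}\circ\hat f$.
\item $h_n$ is injective on every ball of radius $r/4$ of $S_n$.
\item For a suitable $C^1$-structure on its domain, $h_n$ is a complete $cs$-manifold of $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points $g^{-m}\hat f^{\,m}(x)$ and $g^{-m-1}\hat f^{\,m+1}(x)$ are the images under $g^{-m-1}$ of $g(z)$ and $\hat f(z)$, where $z=\hat f^{\,m}(x)$. So they lie on the same unstable leaf of $g$, at distance at most $C\eps\lambda^{m+1}$. This gives the convergence and (1). Item (2) follows from (1) and Lemma~\ref{l.plaques}(b).

Let $P$ be the open ball of radius $r/4$ about $x$ in $S_n$. The tangent spaces of the complete manifold $g^{-m}(S_{n+m})$ belong to the bundle $Dg^{-m}(E^{cs}_f)$. As $E^{cs}_f$ is transverse to $E^u_g$, domination implies that these bundles converge uniformly to $E^{cs}_g$. Now $g^{-m}\hat f^{\,m}$ maps $P$ continuously into that manifold, and the image has diameter less than $r$. For large $m$, the image therefore lies in a single local graph of $g^{-m}(S_{n+m})$, over a ball independent of $m$, in the coordinates at $x$.

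These graphs are uniformly Lipschitz, so a subsequence converges uniformly. The derivatives converge too, as the tangent planes approach the continuous bundle $E^{cs}_g$. The limit is thus a $C^1$-graph tangent to $E^{cs}_g$, and it contains $h_n(P)$. By (2) and invariance of domain, $h_n$ is a homeomorphism from $P$ onto an open subset of this graph. These homeomorphisms define the required $C^1$-structure.

Finally, a path which leaves every compact subset of $S_n$ contains infinitely many disjoint arcs whose endpoints are at distance at least $r/2$ in $M$. By (1), its image under $h_n$ has infinite length. This is completeness.
\end{proof}

\subsection{Continuation of a coherent structure}

\begin{prop}\label{p.local}
Assume that some $f\in\cU$ has a coherent structure with equicontinuous center foliation. Then every $g\in\cU$ has a coherent structure, and there is a homeomorphism $H$, $O(\eps)$-close to the identity, such that
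$$H(\cF^*_f)=\cF^*_g\quad(*=cs,cu,c)\qquad\text{and}\qquad g(H(x))\sim^c_gH(f(x))\quad\text{for all }x.$$
\end{prop}

\begin{proof}
\emph{The center stable foliation.} Apply Lemma~\ref{l.continuation} to all leaves of $\cF^{cs}_f$. The map
$$\hat f(x)=W^{cs}_{f,\loc}(f(x))\cap W^u_{g,\loc}(g(x))$$
is continuous on $M$. Hence so is $h^+=\lim g^{-m}\hat f^{\,m}$, and $g\circ h^+=h^+\circ\hat f$.

Suppose that $h^+(x)=h^+(y)$. Then $h^+(\hat f^{\,k}(x))=h^+(\hat f^{\,k}(y))$ for all $k\geq0$. So the $\hat f$-orbits of $x$ and $y$ are $cs$-pseudo orbits of $f$, with jumps $O(\eps)$, which remain $O(\eps)$-close. By Proposition~\ref{p.expansive} we have $x\sim^{cs}_fy$, and Lemma~\ref{l.continuation}(2) gives $x=y$. An injective continuous self-map of a closed connected manifold is a homeomorphism, so $h^+$ is one.

By Lemma~\ref{l.continuation}(3), the foliation $\cF^{cs}_g:=h^+(\cF^{cs}_f)$ has $C^1$-leaves tangent to $E^{cs}_g$. The map $\hat f=(h^+)^{-1}gh^+$ is a bijection which sends each leaf $W$ of $\cF^{cs}_f$ into $f(W)$, hence onto $f(W)$. Therefore $\cF^{cs}_g$ is $g$-invariant.

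\emph{The center unstable foliation.} The same argument for $f^{-1}$ and $g^{-1}$ gives a homeomorphism $h^-$, $O(\eps)$-close to the identity, and a $g$-invariant foliation $\cF^{cu}_g=h^-(\cF^{cu}_f)$ tangent to $E^{cu}_g$. So $g$ has a coherent structure, and by construction
\begin{equation}\label{e.conj}
g(h^+(x))\sim^{cs}_gh^+(f(x)),\qquad g(h^-(x))\sim^{cu}_gh^-(f(x)).
\end{equation}

\emph{The leaf conjugacy.} We correct $h^+$ and $h^-$ so that each of them preserves the foliation it is not meant to move. Put
$$H_1(x)=W^{cs}_{g,\loc}(h^+(x))\cap W^u_{f,\loc}(x),\qquad H_2(x)=W^{cu}_{g,\loc}(h^-(x))\cap W^s_{g,\loc}(x).$$
These maps are continuous and $O(\eps)$-close to the identity. If $H_1(x)=H_1(y)$, then $x\sim^u_fy$ and $h^+(x)\sim^{cs}_gh^+(y)$. The second relation means $x\sim^{cs}_fy$, so $x=y$. In the same way, $H_2(x)=H_2(y)$ implies $x\sim^s_gy$ and $x\sim^{cu}_fy$, so $x=y$. Hence $H=H_2\circ H_1$ is a homeomorphism.

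Since $H_1(x)\sim^{cu}_fx$ and $H_2(x)\sim^{cs}_gx$ for every $x$, we get
\begin{equation}\label{e.H}
H(x)\sim^{cs}_gh^+(x),\qquad H(x)\sim^{cu}_gh^-(H_1(x))\sim^{cu}_gh^-(x).
\end{equation}
So, for nearby points, $x\sim^*_fy$ is equivalent to $H(x)\sim^*_gH(y)$ when $*=cs,cu$. By Lemma~\ref{l.plaques}(c) the same holds when $*=c$. Thus $H$ maps the three foliations of $f$ onto those of $g$. Finally, (\ref{e.conj}) and (\ref{e.H}) show that $g(H(x))$ and $H(f(x))$ lie in the same $cs$-plaque and in the same $cu$-plaque, hence in the same center plaque.
\end{proof}

\subsection{Proof of Theorem~\ref{t.global}}
We obtain a slightly more general statement.

\begin{otherthm}\label{t.general}
Let $f\in\PH(M)$ have a coherent structure with equicontinuous center foliation. Then every $g$ in the connected component of $f$ has a coherent structure which is the image of that of $f$ under a homeomorphism $H$, homotopic to the identity, such that $H(f(L))=g(H(L))$ for every center leaf $L$.
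\end{otherthm}

\begin{proof}
Let $\mathcal S\subset\PH(M)$ be the set of all $g$ for which the conclusion holds. It contains $f$, and the center foliations obtained on $\mathcal S$ are equicontinuous. Take any $g_0\in\PH(M)$ and the associated neighborhood $\cU$. If $\cU$ meets $\mathcal S$, then $\cU\subset\mathcal S$, by Proposition~\ref{p.local} and composition of the homeomorphisms. Hence $\mathcal S$ is open and closed.
\end{proof}

By Theorem~\ref{t.BB} and Lemma~\ref{l.equi}, this applies to every invariant uniformly compact center foliation. As $H$ preserves uniform compactness, Theorem~\ref{t.global} and its corollary follow.

\section{Uniqueness of the foliations}\label{s.unique}

We say that a coherent structure is \emph{exhaustive} if every complete $cs$-manifold lies in a leaf of $\cF^{cs}$ and every complete $cu$-manifold lies in a leaf of $\cF^{cu}$. To carry this property from $f$ to $g$, we continue a manifold of $g$ back to $f$, where it has to lie in a leaf.

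\begin{lemma}\label{l.exhaustive}
In Proposition~\ref{p.local}, if the structure of $f$ is exhaustive, then so is the structure of $g$.
\end{lemma}

\begin{proof}
Let $S$ be a complete $cs$-manifold of $g$, and $S_n=g^n(S)$. Apply Lemma~\ref{l.continuation} with the roles of $f$ and $g$ exchanged. We get maps $\hat g\colon S_n\to S_{n+1}$ and complete $cs$-manifolds $j_n\colon S_n\to M$ of $f$, with $f\circ j_n=j_{n+1}\circ\hat g$. By assumption, each $j_n(S_n)$ lies in a leaf of $\cF^{cs}_f$.

Fix $x\in S$ and put $z_n=j_n(g^n(x))$. The points $g^{n+1}(x)$ and $\hat g(g^n(x))$ are joined in $S_{n+1}$ by a path of length $O(\eps)$. Its image under $j_{n+1}$ is a path of diameter $O(\eps)$, inside a leaf of $\cF^{cs}_f$, from $z_{n+1}$ to $f(z_n)$. So $(z_n)$ is a $cs$-pseudo orbit of $f$ with jumps $O(\eps)$.

By (\ref{e.conj}), $(h^+(z_n))$ is a $cs$-pseudo orbit of $g$ with jumps $O(\eps)$, and it stays $O(\eps)$-close to the orbit of $x$. The center foliation of $g$ is equicontinuous, so Proposition~\ref{p.expansive} gives $x\sim^{cs}_gh^+(j_0(x))$. Since $h^+(j_0(S))$ lies in a single leaf of $\cF^{cs}_g$, so does $S$. The argument for $cu$-manifolds is symmetric.
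\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.unique}]
Let $f$ be a skew product over the Anosov diffeomorphism $A$. The derivative $D\pi$ is injective on $E^s\oplus E^u$, and it maps $E^s$ into $E^s_A$ and $E^u$ into $E^u_A$. Hence $E^{cs}=D\pi^{-1}(E^s_A)$ and $E^{cu}=D\pi^{-1}(E^u_A)$. Every curve tangent to $E^s_A$ or to $E^u_A$ lies in a leaf of the corresponding foliation of $A$. So the preimages of these foliations form an exhaustive coherent structure, whose center foliation is the fibration.

By Lemma~\ref{l.exhaustive}, we may add exhaustiveness to the definition of $\mathcal S$ in the proof of Theorem~\ref{t.general}. Thus every $g$ in the component of $f$ has an exhaustive coherent structure with uniformly compact center foliation.

A complete $cs$-manifold contained in a leaf covers that leaf. Therefore every foliation tangent to $E^{cs}_g$ equals $\cF^{cs}_g$. A closed manifold tangent to $E^{cs}_g$ would give a compact leaf, contrary to Theorem~\ref{t.BB}. The same holds for $E^{cu}_g$. Finally, by Theorem~\ref{t.BB}, any invariant uniformly compact center foliation comes from a coherent structure, and we have just seen that there is only one.
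\end{proof}

\section{An example, comments and an open question}\label{s.example}

We now prove Theorem~\ref{t.example}. As in \cite{RRU1}, we take an extension of a north-south dynamics on the circle, and we let the circle direction become the strong stable direction over the sink. In \cite{RRU1} the center unstable leaves reach the fiber over the sink in finite distance, and there is no center unstable foliation. Here the fiber carries an Anosov flow, which runs forward over the source and backward over the sink. This reversal makes the leaves spiral towards the fiber without touching it. The flow we write down is a modification of a foliated geodesic flow, in the sense of \cite{BGM}.

\subsection{The flow}
Let $Y$ be the mapping torus of a hyperbolic matrix in $SL(2,\mathbb Z)$ with eigenvalues $e^{\pm\ell}$. Its universal cover has coordinates $(s,u,t)$. The deck group is generated by a lattice of translations of the $(s,u)$-plane and by $(s,u,t)\mapsto(e^\ell s,e^{-\ell}u,t+\ell)$. The vector fields $V=e^t\partial_s$, $U=e^{-t}\partial_u$, $\partial_t$ and the forms $\omega=e^{-t}ds$, $dt$ are defined on $Y$. Put
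$$M=Y\times(\mathbb R/2\pi\mathbb Z),\qquad T=\{\theta=0\},\qquad R=\{\theta=\pi\},$$
where $\theta$ is the circle coordinate. Let $\chi(\theta)$ be a smooth function equal to $1$ near $0$ and to $0$ near $\pi$, and let
$$w=|\sin\theta|^{-1/2},\qquad p=\chi w,\qquad q=(\chi-1)w,\qquad \beta=2\chi'w\sin\theta .$$
The function $p$ is smooth for $\theta\ne0$, the function $q$ is smooth for $\theta\ne\pi$, and $\beta$ is smooth everywhere. We consider the flow $\psi_\tau$ of the smooth vector field
$$Z=\beta\,V-\cos\theta\;\partial_t-2\sin\theta\;\partial_\theta .$$
From $w'=-\frac12w\cot\theta$ we get $\beta-p\cos\theta-2p'\sin\theta=0$, and the same identity for $q$. So, on the universal cover of $Y$, the functions $s+pe^t$ and $s+qe^t$ are first integrals of $Z$. Their differentials are $e^t$ times the forms
$$\alpha^{cu}=\omega+p\,dt+p'\,d\theta\ \text{ on }M\setminus T,\qquad \alpha^{cs}=\omega+q\,dt+q'\,d\theta\ \text{ on }M\setminus R .$$

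\begin{lemma}\label{l.foliations}
The kernels of $\alpha^{cu}$ and $\alpha^{cs}$ extend to transverse $C^1$ hyperplane fields $E^{cu}$ and $E^{cs}$ on $M$. They are tangent to flow-invariant $C^1$-foliations, which have $T$ and $R$ respectively as a leaf. The bundle $E^c=E^{cs}\cap E^{cu}$ is spanned by $Z$ and $U$.
\end{lemma}

\begin{proof}
Near $T$ and near $R$ respectively, we have
\begin{align*}
\alpha^{cu}/p'&=d\theta-2\tan\theta\,\bigl(dt+|\sin\theta|^{1/2}\omega\bigr),\\
\alpha^{cs}/q'&=d\theta-2\tan\theta\,\bigl(dt-|\sin\theta|^{1/2}\omega\bigr).
\end{align*}
The right-hand sides are $C^1$ across $T$ and $R$, where they equal $d\theta$. The extended fields are integrable on a dense open set, hence involutive by continuity. The Frobenius theorem gives the foliations, and $T$ and $R$ are leaves.

Outside $T\cup R$, both forms take the value $1$ on $V$, and their difference $w\,dt+w'd\theta$ is not zero. So they are independent. On $T\cup R$ the two hyperplanes are $\ker d\theta$ and $\ker\omega$. This proves transversality. Both hyperplanes contain the independent vectors $Z$ and $U$. In particular the flow preserves every leaf of both foliations.
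\end{proof}

\subsection{Partial hyperbolicity}
Give $E^c$ the norm for which $Z,U$ is an orthonormal basis. Since $[Z,U]=\cos\theta\,U$, the derivative of the flow is diagonal in this basis, with infinitesimal growth rates $0$ and $-\cos\theta$.

On the line bundles $TM/E^{cu}$ and $TM/E^{cs}$, choose $C^1$ norms which are given on $T\cup R$ by $|d\theta|$ or $|\omega|$, whichever applies. The infinitesimal growth rates $a^s$ on $TM/E^{cu}$ and $a^u$ on $TM/E^{cs}$ are continuous functions on $M$. Along $T\cup R$, the rate of $|d\theta|$ is $-2\cos\theta$ and the rate of $|\omega|$ is $\cos\theta$. This gives the following values.
$$\begin{array}{c|ccc}
 & a^s & \text{rates on }E^c & a^u\\ \hline
T & -2 & -1,\ 0 & 1\\
R & -1 & 0,\ 1 & 2
\end{array}$$
So, on a neighborhood of $T\cup R$,
$$a^s+\tfrac12\le\min\{0,-\cos\theta\},\qquad \max\{0,-\cos\theta\}\le a^u-\tfrac12 .$$
As $\dot\theta=-2\sin\theta$, the time that an orbit spends outside this neighborhood is uniformly bounded. Integrating, we find $K$ such that, at every point and for all $\tau\ge0$,
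\begin{equation}\label{e.dom}
\begin{aligned}
\|D\psi_\tau\|_{TM/E^{cu}}&\le Ke^{-\tau/2}\,m(D\psi_\tau|_{E^c}),\\
\|D\psi_\tau|_{E^c}\|&\le Ke^{-\tau/2}\,\|D\psi_\tau\|_{TM/E^{cs}} .
\end{aligned}
\end{equation}
Here $m$ denotes the minimal expansion, and $m(D\psi_\tau|_{E^c})\le1\le\|D\psi_\tau|_{E^c}\|$.

\begin{proof}[Proof of Theorem~\ref{t.example}]
Choose a continuous line field $E'$ with $E^{cs}=E^c\oplus E'$, so that $E'\cong TM/E^{cu}$. In this decomposition, write
$$D\psi_N=\begin{pmatrix}A&B\\0&D\end{pmatrix}.$$
The graph of a bundle map $L\colon E'\to E^c$ is $\psi_N$-invariant if and only if
$$L_x=A_x^{-1}\bigl(L_{\psi_N(x)}D_x-B_x\bigr).$$
By (\ref{e.dom}), the right-hand side is a contraction in $L$ when $N$ is large. Its unique continuous fixed point defines a line field $E^s$, which by uniqueness is invariant under the whole flow. The action on $E^s$ is conjugate to the action on $TM/E^{cu}$. Reversing time, we obtain in the same way an invariant line field $E^u\subset E^{cu}$ transverse to $E^c$.

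By (\ref{e.dom}), $f=\psi_1$ is partially hyperbolic for the splitting $E^s\oplus E^c\oplus E^u$. By Lemma~\ref{l.foliations}, it is dynamically coherent, with the compact center unstable leaf $T$ and the compact center stable leaf $R$.

Both foliations are $C^1$ and normally hyperbolic. By \cite[Theorems 7.1 and 7.2]{HPS}, such a foliation is plaque expansive, and every $C^1$-close diffeomorphism has an invariant foliation homeomorphic to it and tangent to the corresponding bundle. This gives the last assertion.
\end{proof}

\subsection{Comments}
Lemma~\ref{l.continuation} does not use any foliation. It therefore shows that the existence of a closed immersed manifold tangent to $E^{cs}$, or to $E^{cu}$, is an open and closed property in $\PH(M)$. Such manifolds exist throughout the component of the example, and nowhere in the component of a skew product.

Our results answer \cite[Question 1]{M} for uniformly compact center foliations, and for coherent structures with equicontinuous center. They do not decide it for an arbitrary plaque expansive foliation. Also, Theorem~\ref{t.unique} concerns complete manifolds only, and leaves open its local analogue, which is known when $\dim E^c=1$ \cite[Proposition C']{M}.

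\begin{question}
Let $g$ be in the connected component of a skew product, with $\dim E^c\ge2$. Is every $C^1$-curve tangent to $E^c_g$ contained in a center leaf?
\end{question}

\end{document}
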